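\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\E}{\mathrm{E}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ad}{Ad}
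\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PGL}{PGL}

\title{$J$-invariant and the centralizer\\ of a principal nilpotent element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a split semisimple group and $e$ a principal nilpotent element
of its Lie algebra over $\zz$. We prove that the Chow ring of $G$, as a Hopf
algebra over $\zz$, is the coordinate ring of the centralizer of $e$ in the
opposite maximal unipotent subgroup. Its coactions on the Chow rings of flag
varieties, as well as the Steenrod operations, are induced by the action of $G$
on these varieties. It follows that the $J$-invariant modulo $p$ of a
$G$-torsor over an arbitrary field is given by an infinitesimal subgroup of $G$
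in characteristic $p$. We apply this to rational cycles, function fields of flag
varieties, Kac's exceptional degrees and the Springer map.
\end{abstract}

\section*{Introduction}

Let $G$ be a split semisimple algebraic group over a field $F$, let $B$ be a Borel
subgroup and $E$ a $G$-torsor. V.~Petrov, N.~Semenov and K.~Zainoulline
\cite{PSZ} showed that the Chow motive of $E/B$ modulo a prime $p$ is a sum of
twists of a single indecomposable motive $\RR_p(E)$. Its size is measured by
the $J$-invariant of $E$, a tuple of integers attached to a presentation
\begin{equation}\label{kac}
\CH(G)/p=\ff_p[x_1,\ldots,x_r]/(x_1^{p^{k_1}},\ldots,x_r^{p^{k_r}}),
\qquad \deg x_i=d_i,\quad k_i\ge 1.
\end{equation}
This paper answers the question of what geometric object stands behind these numbers.

The ring $\CH(G)$ was described by A.~Grothendieck \cite{Gr58} as a quotient of
$\CH(G/B)$. The numbers $d_i$ and $k_i$ were tabulated by V.~Kac \cite{Kac}, and
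integral presentations were found type by type, see for instance \cite{Ma74, KN}.
Later Petrov and Semenov \cite{PS21} made essential use of the coproduct of
$\CH(G)$ and of its coaction on $\CH(G/P)$. They recast the $J$-invariant as a
quotient Hopf algebra of $\CH(G)/p$. The theory is thus governed by the finite
group scheme $\Spec\CH(G)$. We show that this group scheme is a subgroup of
$G$ itself.

Regard $G$ as a Chevalley group over $\zz$. Let $e$ be the sum of the simple root
vectors, $U^-$ the unipotent radical of the opposite Borel subgroup, and
$$
C=\{u\in U^-\mid \Ad(u)e=e\}
$$
the scheme-theoretic centralizer. For a parabolic subgroup $P\supset B$ let
$Z_P\subset G/P$ be the zero scheme of the vector field defined by $e$. The group
$C$ acts on $Z_P$. Our main result is the following (see
Theorems~\ref{main}, \ref{steenrod}, \ref{rational} and \ref{reduction}).

\begin{mainthm}
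Let $G$ be a split semisimple group of any isogeny type.
\begin{enumerate}
\item[(i)] There is a canonical isomorphism of graded Hopf algebras over $\zz$
$$
\CH(G)\simeq\OO(C).
$$
Together with an isomorphism $\CH(G/P)\simeq\OO(Z_P)$, it identifies the coaction of
$\CH(G)$ on $\CH(G/P)$ with the action of $C$ on $Z_P$.
\item[(ii)] Let $p\ne\operatorname{char}F$. The total Steenrod operation on
$\CH(G/P)/p$ is the action of any element $b\in B(\overline\ff_p)$ such that
$\Ad(b)e=e+e^{[p]}$.
\item[(iii)] A $G$-torsor $E$ over $F$ determines a subgroup scheme
$\JJ(E)\subset C_{\ff_p}$ whose coordinate ring has the Poincar\'e polynomial of
$\RR_p(E)$. The rational cycles modulo $p$ on $E/B$ are exactly the $\JJ(E)$-invariant
functions on $Z_B$, and
$$
\JJ(E_{F(E/P)})=\JJ(E)\cap P.
$$
\end{enumerate}
\end{mainthm}

The field $F$ is arbitrary. Thus a torsor over a field of characteristic zero gives
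an infinitesimal subgroup of $G$ in characteristic $p$.

The theorem turns several tables into linear algebra. Kac's numbers $d_i$ are the
degrees in which $\ad e$ has a kernel on $\Lie U^-\otimes\ff_p$. This connects them with
the elementary divisors of $\ad e$ studied by T.~Springer \cite{Sp66}. The variety
$E/P$ is generically split at $p$ if and only if $\Lie\JJ(E)\cap\Lie P=0$, which
is a uniform version of the classification in \cite{PS10}. In the other direction,
we find that in characteristic $p$ the Springer map is purely inseparable of degree
$\dim\CH(G)/p$. For $\E_8$ this degree is $128$, $9$ and $5$ when $p=2,3,5$.
For other pathologies of regular centralizers in small characteristic see \cite{Co26}.

The proof has two ingredients. The first is the description of cohomology by
the zeros of a vector field, due to J.~Carrell and D.~Lieberman \cite{CL} and
E.~Akyildiz and Carrell \cite{AC}, with equivariant versions by M.~Brion and Carrell
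\cite{BC} and T.~Hausel and K.~Rychlewicz \cite{HR}. These results are stated over
$\mathbb C$, where $C$ is trivial. We need an integral form for flag varieties
and include a short proof of it. The second ingredient is that the zero scheme of the family
$e+t$, $t\in\Lie T$, is a groupoid. Its coordinate ring has no torsion, so
its composition law can be compared with multiplication in $G$ after tensoring with $\qq$. The
torsion appears only when we pass to the stabilizer of $t=0$.

The closest analogue known to us is the theorem of Z.~Yun and X.~Zhu \cite{YZ},
which builds on work of V.~Ginzburg and D.~Peterson. It computes the homology of the based
loop group from the centralizer of a principal nilpotent element in the Borel subgroup
of the dual group whose Lie algebra contains that element. Our theorem concerns the opposite
half of a centralizer, which is purely infinitesimal. In characteristic zero, the
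relation between divided differences and Whittaker reduction is studied in \cite{Gi18}.

The new results are the identifications in (i) and (ii) and the resulting
realization of the $J$-invariant inside $G$. The numerical tables were known, and so were
the abstract Hopf algebra $\OO(\JJ(E))$ and its role in motivic decompositions
\cite{PSZ, PS21}. We do not decide which subgroups of $C_{\ff_p}$ come from
torsors, and we do not obtain complete decompositions of flag varieties
that are not generically split.

Section~\ref{sec:prel} collects the facts that we use. In Section~\ref{sec:zeros}
we study the zero schemes. Parts (i), (ii) and (iii) are proved in
Sections~\ref{sec:main}, \ref{sec:st} and \ref{sec:J}. We close with applications
and examples.


\section{Chow rings of flag varieties}\label{sec:prel}

\begin{ntt}
Let $G$ be a pinned split semisimple group over $\zz$ with maximal torus $T$ and
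Borel subgroup $B=TU$. We write $\Phi\supset\Phi^+\supset\Delta$ for the roots, the positive roots and
the simple roots, and $W$ for the Weyl group. Lie algebras are denoted by Gothic letters and
are also regarded as affine spaces over $\zz$. For $\alpha\in\Phi^+$ we choose root vectors
$e_\alpha$, $f_\alpha$ of weights $\pm\alpha$ such that $h_\alpha=[e_\alpha,f_\alpha]$
is the coroot. The corresponding root homomorphisms are $x_{\pm\alpha}$. The height of
roots defines a grading $\fg=\bigoplus\fg_i$, and
$$
e=\sum_{\alpha\in\Delta}e_\alpha\in\fg_1 .
$$
Let $P\supset B$ be a parabolic subgroup. We denote by $\Phi_P$ and $W_P$ the root system and
the Weyl group of its Levi subgroup, and by $o\in G/P$ the base point. The unipotent radical
$U_P^-$ of the opposite parabolic subgroup is identified with the big cell of $G/P$.

Let $S=\OO(\ft)$ be the symmetric algebra of the character group of $T$, and set
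$\delta=\prod_{\alpha\in\Phi^+}\alpha\in S$. For a graded ring $A$ we denote by $A^+$ its
ideal of elements of positive degree. Chow rings of $\zz$-schemes are taken after base change to a
fixed field $F$, and $\Ch=\CH/p$.
\end{ntt}

\begin{ntt}\label{equiv}
Let $H_P=\CH_T(G/P)=\CH_B(G/P)$ and $H=H_B$. We use the following standard facts
(see \cite[\S6]{Bri} and \cite[Ch.~XI]{Ku}).
\begin{enumerate}
\item[(a)] The Schubert classes form an $S$-basis of $H_P$, and
$H_P/S^+H_P=\CH(G/P)$. Pull-back makes $H_P$ a direct summand of the $S$-module $H$.
\item[(b)] Restriction to the fixed points is an embedding
$H_P\subset\Map(W/W_P,S)$, which becomes an isomorphism after inverting $\delta$.
Up to sign, the push-forward $H_P\to S$ is
$$
\lambda_P(f)=\sum_{w\in W/W_P}\frac{f(w)}{\delta_P(w)},\qquad
\delta_P(w)=\prod_{\alpha\in\Phi^+\setminus\Phi_P}w(\alpha).
$$
\item[(c)] For $\alpha\in\Delta$ and $f\colon W\to S[\delta^{-1}]$ set
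$(\partial_\alpha f)(w)=(f(w)-f(ws_\alpha))/w(\alpha)$. Then $f\in H$ if and only if
$(\partial_{\alpha_1}\cdots\partial_{\alpha_m}f)(1)\in S$ for all $m\ge0$ and all
$\alpha_1,\ldots,\alpha_m\in\Delta$.
\end{enumerate}
The expressions in (c) are, up to sign, the integrals of $f$ over the Bott--Samelson
varieties. So (c) says that their classes span $H$ and that the intersection pairing on $H$ is perfect.
\end{ntt}

\begin{ntt}\label{groth}
A character $\chi$ of $T$ defines a $G$-equivariant line bundle $G\times^B\chi$ on $G/B$.
Denote its first Chern classes by $c^T(\chi)\in H$ and $c(\chi)\in\CH(G/B)$, so that
$c^T(\chi)(w)=w(\chi)$. The classes $c(\chi)$ generate the ring $\CH(G/B)\otimes\qq$.
By \cite{Gr58} the pull-back
$$
\pi\colon\CH(G/B)\to\CH(G)
$$
is surjective, and its kernel is the ideal generated by the $c(\chi)$. In particular,
$\CH(G\times G)=\CH(G)\otimes\CH(G)$, and multiplication in $G$ makes $\CH(G)$ a Hopf algebra.

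Since $G/P$ is cellular, $\CH(Y\times G/P)=\CH(Y)\otimes\CH(G/P)$ for every smooth
variety $Y$. Hence the action of $G$ defines the \emph{coaction}
$\CH(G/P)\to\CH(G)\otimes\CH(G/P)$.
\end{ntt}

\begin{ntt}[Tate's lemma {\cite[Appendix]{MR}}]\label{tate}
Let $A=S[y_1,\ldots,y_d]/(g_1,\ldots,g_d)$, where the $g_i$ form a regular sequence and $A$ is
a finite projective $S$-module. Then $\Hom_S(A,S)$ is a free $A$-module of rank one. It has a
generator $\lambda$ such that
$$
\Tr_{A/S}(a)=\lambda\big(a\cdot\det(\partial g_i/\partial y_j)\big)\quad\text{for all }a\in A.
$$
\end{ntt}


\section{Zeros of a principal nilpotent element}\label{sec:zeros}

This section gives the integral form of the results of \cite{AC, BC, HR} that we need
(Proposition~\ref{ac}).

\begin{dfn}
Let $\Gamma_P\subset\ft\times G/P$ be the zero scheme of the family of vector fields
$e+t$, $t\in\ft$. It is given by the condition
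$$
\Ad(g^{-1})(e+t)\in\fp
$$
on a pair $(t,gP)$. Let $Z_P$ be its fiber over $t=0$. We write $\Gamma=\Gamma_B$ and $Z=Z_B$.
\end{dfn}

\begin{lem}\label{finite}
The scheme $\Gamma_P$ is contained in $\ft\times U_P^-$, where it is defined by a regular
sequence of length $\dim U_P^-$. The ring $\OO(\Gamma_P)$ is a finite free graded $S$-module.
\end{lem}

\begin{proof}
First we check that $o$ is the only geometric point of $Z_P$ in any characteristic.
Let $uwP$ be such a point, with $u\in U$ and $w\in W$. Then $\Ad(w)\fp$ contains
$\Ad(u^{-1})e\in e+\fg_{\ge2}$. The space $\Ad(w)\fp$ is a sum of $\ft$ and root spaces.
Therefore all simple roots are roots of $wPw^{-1}$. Hence $wPw^{-1}\supset B$ and $w\in W_P$.

Let $\rho$ be the cocharacter of the adjoint torus which defines the height grading. The action
$s\cdot(t,y)=(s^{-1}t,\rho(s)y)$ of $\Gm$ preserves $\Gamma_P$ and $\ft\times U_P^-$.
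The image of $\Gamma_P\setminus(\ft\times U_P^-)$ in $\ft$ is closed, is invariant under
scaling, and does not meet the zero section. So it is empty.

Thus $\Gamma_P$ is both affine and proper over $\ft$, hence finite. Write
$U_P^-=\Spec\zz[y_1,\ldots,y_d]$, where the root coordinate $y_i$ has degree equal to the height
of the corresponding positive root. Our vector field is $\sum g_i\,\partial/\partial y_i$ with
$g_i$ homogeneous, and $\OO(\Gamma_P)=S[y_1,\ldots,y_d]/(g_1,\ldots,g_d)$. All fibers over $\ft$
are finite, so the $g_i$ form a regular sequence and $\OO(\Gamma_P)$ is flat over $S$.
A finite flat graded $S$-module is free.
\end{proof}

\begin{lem}\label{generic}
Over $S[\delta^{-1}]$ the scheme $\Gamma_P$ is the disjoint union of the sections
$\gamma_w=nwP$, $w\in W/W_P$, where $n\in U(S[\delta^{-1}])$ satisfies $\Ad(n)t=e+t$.
The Jacobian $\det(\partial g_i/\partial y_j)$ takes the value $\pm\delta_P(w)$ at $\gamma_w$,
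with a sign independent of $w$.
\end{lem}

\begin{proof}
Let $U'\subset U$ be the subgroup defined by a closed set of positive roots. We have
$\Ad(x_\alpha(c))t=t-c\,\alpha(t)e_\alpha$. Induction on the height shows that
$u\mapsto\Ad(u)t-t$ is an isomorphism $U'\to\Lie U'$ when $\delta(t)$ is invertible.
Taking $U'=U$ we obtain $n$. It remains to study the zeros of the vector field $t$.

Let $uwP$ be a geometric zero, where $u\in U'=U\cap wU_P^-w^{-1}$. Then
$\Ad(u^{-1})t-t$ lies in $\Lie U'\cap\Ad(w)\fp=0$, so $u=1$. The Jacobian at a zero is the
determinant of the linearization of the vector field. At $wP$ this is the determinant of
$t$ on $\fg/\Ad(w)\fp$, which equals $\pm\delta_P(w)$. It is invertible, so all zeros are simple.
\end{proof}

By these lemmas, evaluation at the sections $\gamma_w$ embeds $\OO(\Gamma_P)$ into the ring
$\Map(W/W_P,S[\delta^{-1}])$.

\begin{ntt}\label{target}
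Let $P=B$. For a point $(t,gB)$ of $\Gamma$ let $\tau(t,gB)$ be the image of
$\Ad(g^{-1})(e+t)$ in $\fb/\fu=\ft$. This defines a morphism $\tau\colon\Gamma\to\ft$, and
$\tau(\gamma_w)=w^{-1}t$. For $u\in U^-$ the element $\Ad(u^{-1})(e+t)$ lies in
$e+\fg_{\le0}$, which meets $\fb$ in $e+\ft$. Therefore
\begin{equation}\label{groupoid}
\Gamma=\{(t,u,t')\in\ft\times U^-\times\ft\mid \Ad(u)(e+t')=e+t\},\qquad t'=\tau(t,u).
\end{equation}
So $\Gamma$ is a groupoid over $\ft$, with composition given by multiplication in $U^-$.
\end{ntt}

\begin{lem}\label{demazure}
The subring $\OO(\Gamma)\subset\Map(W,S[\delta^{-1}])$ is stable under the operators
$\partial_\alpha$.
\end{lem}

\begin{proof}
For $\alpha\in\Delta$ the element $x_{-\alpha}(c)$ fixes $e_\beta$ for every simple root
$\beta\ne\alpha$. A computation in rank one gives
$$
\Ad(x_{-\alpha}(c))(e+t')=e+(t'-c\,h_\alpha)+c\,(\alpha(t')-c)f_\alpha .
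$$
For $c=\alpha(t')$ the right-hand side is $e+s_\alpha t'$. Hence the formula
$$
\sigma_\alpha(t,u,t')=\big(t,\ u\,x_{-\alpha}(-\alpha(t')),\ s_\alpha t'\big)
$$
defines an endomorphism of $\Gamma$ over $\ft$. Comparing the values of $\tau$ we get
$\sigma_\alpha(\gamma_w)=\gamma_{ws_\alpha}$. On the closed subscheme $\alpha(t')=0$ the map
$\sigma_\alpha$ is the identity. So for $f\in\OO(\Gamma)$ the function $f-\sigma_\alpha^*f$ is
divisible by $\alpha\circ\tau$ in $\OO(\Gamma)$. The value of $\alpha\circ\tau$ at $\gamma_w$ is
$w(\alpha)$, so the quotient is $\partial_\alpha f$.
\end{proof}

\begin{prop}\label{ac}
The subrings $\OO(\Gamma_P)$ and $H_P$ of $\Map(W/W_P,S[\delta^{-1}])$ coincide.
This gives isomorphisms of graded rings
$$
\CH_T(G/P)\simeq\OO(\Gamma_P),\qquad \CH(G/P)\simeq\OO(Z_P),
$$
compatible with the projection $G/B\to G/P$. For $P=B$ they take $c^T(\chi)$ and $c(\chi)$ to
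$\chi\circ\tau$.
\end{prop}

\begin{proof}
The section $\gamma_1$ is the constant section $o$, so $f(1)\in S$ for all $f\in\OO(\Gamma)$.
By Lemma~\ref{demazure} and \ref{equiv}(c) we have $\OO(\Gamma)\subset H$.

A function on $\Gamma_P$ pulls back to an element of $H$, and it lies in $H_P[\delta^{-1}]$ by
\ref{equiv}(b). Since $H_P$ is a direct summand of the free module $H$, we get
$\OO(\Gamma_P)\subset H_P$.

Apply \ref{tate} to $\OO(\Gamma_P)$. By Lemma~\ref{generic} the generator $\lambda$ is
$\pm\lambda_P$. So the pairing $(f,f')\mapsto\lambda_P(ff')$ is perfect on $\OO(\Gamma_P)$.
On the larger lattice $H_P$ it still takes values in $S$. Hence the two lattices are equal.

The functions $c^T(\chi)$ and $\chi\circ\tau$ both take the value $w(\chi)$ at $w$.
They have degree one and generate $H\otimes\qq$ over $S\otimes\qq$, so the gradings agree. Reducing modulo
$S^+$ gives the second isomorphism.
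\end{proof}


\section{The Chow ring of a split group}\label{sec:main}

\begin{dfn}
Let $C\subset U^-$ be the scheme-theoretic centralizer of $e$. By \eqref{groupoid} it is the
closed subscheme of $Z$ given by $\tau=0$. It is a finite group scheme over $\zz$, in
general not flat. Its action on $G/P$ preserves $Z_P$.
\end{dfn}

We can now prove the first part of the main theorem.

\begin{thm}\label{main}
The isomorphism $\CH(G/B)\simeq\OO(Z)$ induces an isomorphism of graded Hopf algebras
$\CH(G)\simeq\OO(C)$. For every $P$ the coaction
$$
\CH(G/P)\to\CH(G)\otimes\CH(G/P)
$$
is the comorphism of the action $C\times Z_P\to Z_P$.
\end{thm}

\begin{proof}
Set $X=G/B$. By \ref{groth} and Proposition~\ref{ac} the kernel of $\pi$ is the ideal of $C$ in $Z$.
So $\CH(G)\simeq\OO(C)$ as graded rings, and $\pi$ becomes restriction to $C$.

The action of $G$ on $X$ factors as
$$
G\times X\xrightarrow{\ q\ }G\times^BX\xrightarrow{\ m\ }X .
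$$
The variety $G\times^BX$ is a cellular fibration over $G/B$. By the Leray--Hirsch theorem
\cite[Proposition~1]{EG} we have
$$
\CH(G\times^BX)=\CH(X)\otimes_SH,
$$
where $S$ acts on $\CH(X)$ through $c$. This ring is a free abelian group. In these terms
$q^*$ is reduction modulo $S^+$,
$$
\CH(X)\otimes_SH\to\CH(G)\otimes\CH(X).
$$
The line bundle $G\times^B\chi$ is $G$-equivariant, so $m^*c(\chi)=1\otimes c^T(\chi)$.

On the other hand, form the fiber product $Z\times_\ft\Gamma$ with respect to
$\tau\colon Z\to\ft$ and the first projection $\Gamma\to\ft$. By Proposition~\ref{ac} its
coordinate ring is again $\CH(X)\otimes_SH$. Composition in the groupoid \eqref{groupoid}
is a morphism
$$
\mu\colon Z\times_\ft\Gamma\to Z,\qquad
\big((0,u,t'),(t',u',t'')\big)\mapsto(0,uu',t''),
$$
and $\mu^*(\chi\circ\tau)=1\otimes(\chi\circ\tau)$.

Thus $m^*$ and $\mu^*$ are ring homomorphisms $\CH(X)\to\CH(X)\otimes_SH$ which agree on
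the classes $c(\chi)$. These classes generate $\CH(X)\otimes\qq$, and the target has no torsion.
Hence $m^*=\mu^*$.

Reduction modulo $S^+$ is restriction to the subscheme $t'=0$ of $Z\times_\ft\Gamma$.
This subscheme is $C\times Z$, and $\mu$ restricts to the action of $C$ on $Z$. This proves the
claim about the coaction for $P=B$.

The map $G\to X$ is $G$-equivariant and $\pi$ is surjective. So the coproduct of $\CH(G)$ is
obtained from the coaction by applying $\pi$. It is therefore the comorphism of the multiplication
$C\times C\to C$.

Finally, both $G/B\to G/P$ and $Z\to Z_P$ are equivariant. The map $\CH(G/P)\to\CH(X)$ is split
injective, so it stays injective after tensoring with $\CH(G)$. The claim for $P$ follows from the
claim for $B$.
\end{proof}


\section{Steenrod operations}\label{sec:st}

\begin{ntt}\label{regular}
Let $k=\overline\ff_p$. In this section $G$, $\fg$, $\Gamma$ and $Z_P$ are considered over $k$.
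We use the fact that $e$ is regular in every characteristic, that is, its centralizer in $G$
has dimension $\dim T$ (see \cite{Sp66} and, for bad primes, \cite{Ke}).

It follows that the orbit $\Ad(U)e\subset e+\fg_{\ge2}$ has dimension at least
$\dim U-\dim T=\dim\fg_{\ge2}$. Orbits of unipotent groups on affine varieties are closed, so
$\Ad(U)e=e+\fg_{\ge2}$. Since $e^{[p]}\in\fg_p$, there is an element $b\in B(k)$ with
$$
\Ad(b)e=e+e^{[p]}.
$$

Assume that $\operatorname{char}F\ne p$, and let $\St$ be the total Steenrod operation of
\cite{Bro}. It is a ring endomorphism of the ordinary and equivariant Chow rings modulo $p$.
It commutes with pull-backs and takes a class $a$ of degree one to $a+a^p$.
\end{ntt}

\begin{thm}\label{steenrod}
Any such element $b$ preserves $Z_P\subset G/P$. For $f\in\Ch(G/P)$, viewed as a function on $Z_P$,
we have
$$
(\St f)(z)=f(b^{-1}z).
$$
\end{thm}

\begin{proof}
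The statement does not change if we pass to the adjoint group. So we assume that $G$ is adjoint.
Then all roots are non-zero modulo $p$, and $\delta\ne0$ in $S\otimes k$.

Consider the $G$-equivariant morphism $\theta\colon\fg\to\fg$, $\theta(x)=x+x^{[p]}$.
It preserves every $\fp$. On $\fb/\fu=\ft$ it induces the map with
$\theta^*\chi=\chi+\chi^p=\St\chi$. Every zero of $x$ on $G/P$ is a zero of $\theta(x)$.
In particular $Z_P\subset bZ_P$. The two schemes have the same length, so they are equal. Since
$\Ch(G/P)\subset\Ch(G/B)$, it is enough to prove the formula for $P=B$.

Consider the morphism of smooth varieties
$$
B\times\ft\to\fb,\qquad(\beta,s)\mapsto\Ad(\beta)(e+s).
$$
Its fiber through $(b,0)$ is a coset of the centralizer of $e$ in $B$. It has dimension at most
$\dim T$, so the morphism is flat at $(b,0)$. Pull it back along $\ft\to\fb$,
$t\mapsto\theta(e+t)$, and let $R$ be the local ring of the pull-back at the point $t=0$,
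$(\beta,s)=(b,0)$. Then $R$ is flat over $S\otimes k$, and over $R$ we have
$$
\Ad(\beta)(e+s)=\theta(e+t).
$$
Projecting to $\ft$ we see that $s=\theta(t)$. We obtain a morphism
$$
\Psi\colon\Gamma\times_\ft\Spec R\to\Gamma,\qquad(t,y)\mapsto(\theta(t),\beta^{-1}y).
$$

We claim that $\Psi^*f=\St f$ in $H\otimes_SR$ for all $f\in H/p$. The element $\delta$ is not a
zero divisor in $R$, and $H$ is free over $S$. So it suffices to compare the values at the
sections $\gamma_w$ over $R[\delta^{-1}]$. In this ring
$\delta(\theta(t))=\delta\cdot\prod_{\alpha\in\Phi^+}(1+\alpha^{p-1})$ is invertible, so
Lemma~\ref{generic} applies to $\theta(t)$ as well. By that lemma $\gamma_w$ is the only zero in the
Bruhat cell $BwB/B$. Since $\beta$ preserves this cell,
$\Psi(\gamma_w(t))=\gamma_w(\theta(t))$. Therefore
$$
(\Psi^*f)(w)=\theta^*(f(w))=\St(f(w))=(\St f)(w),
$$
which proves the claim. Over the closed point of $\Spec R$ the morphism $\Psi$ is
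$z\mapsto b^{-1}z$, and the theorem follows.
\end{proof}


\section{$J$-invariant as a subgroup scheme}\label{sec:J}

In this section $C$, $Z$ and $Z_P$ are considered over $\ff_p$. They are finite local schemes.
The order of a finite group scheme $\JJ$ is $|\JJ|=\dim\OO(\JJ)$.

\begin{ntt}
Let $E$ be a right $G$-torsor over $F$. Over a splitting field the Chow ring of $E/P$ is canonically
identified with that of $G/P$. A cycle is called \emph{rational} if it is defined over $F$.
Thus the rational cycles form graded subrings
$$
A\subset\Ch(G/B)=\OO(Z),\qquad
A_P\subset\Ch(G/B\times G/P)=\OO(Z\times Z_P),
$$
where $A=A_G$. The classes $c(\chi)$ are rational, because they come from the line bundles
$E\times^B\chi$.
\end{ntt}

\begin{dfn}
Let $\JJ(E)\subset Z$ be the closed subscheme defined by the rational cycles of positive codimension.
Since $c(\chi)\in A$, it is contained in $C$.
\end{dfn}

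By Theorem~\ref{main}, the ring $\OO(\JJ(E))$ is the quotient of $\Ch(G)$ considered in \cite{PS21}.

\begin{thm}\label{rational}
The scheme $\JJ=\JJ(E)$ is a subgroup of $C$, and for every $P$ we have
$$
A_P=\OO(Z\times Z_P)^{\JJ}.
$$
In particular $A=\OO(Z)^\JJ$. If $(j_1,\ldots,j_r)$ is the $J$-invariant of $E$
in the sense of \cite[Definition~4.6]{PSZ}, then the Poincar\'e polynomial of $\OO(\JJ)$ is
$$
\prod_{i=1}^r\frac{1-t^{d_ip^{j_i}}}{1-t^{d_i}} .
$$
\end{thm}

\begin{proof}
Set $Y=Z\times Z_P$. The pull-back $\Ch(E/B)\to\Ch(E)$ is surjective, since $E\to E/B$ is a
$B$-torsor. So the image of $\Ch(E)$ in $\Ch(G)$ is $\pi(A)$. The $F$-morphism
$$
E\times G/B\times G/P\to E/B\times E/P,\qquad
(\varepsilon,gB,g'P)\mapsto(\varepsilon gB,\varepsilon g'P)
$$
becomes the diagonal action over a splitting field. By the K\"unneth formula of \ref{groth} and
Theorem~\ref{main}, the comorphism of $C\times Y\to Y$ takes $A_P$ into $\pi(A)\otimes\OO(Y)$.
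Functions from $\pi(A)$ are constant on $\JJ$. Hence
$$
f(gy)=f(y)\qquad\text{for all }f\in A_P
$$
and all points $g$ of $\JJ$ and $y$ of $Y$ with values in any $\ff_p$-algebra.

Conversely, if a point $g$ of $C$ fixes every $f\in A$, then $f(g\cdot o)=f(o)=0$ for $f\in A^+$,
so $g$ is a point of $\JJ$. Thus $\JJ$ is the subgroup of $C$ which fixes all elements of $A$,
and $A_P\subset\OO(Y)^\JJ$.

The group $\JJ$ acts on $Z\subset U^-$ by left translations, so it acts freely on $Y$.
By \cite[\S12, Theorem~1]{Mu} the ring $\OO(Y)$ is free of rank $|\JJ|$ over $\OO(Y)^\JJ$. Therefore
\begin{equation}\label{count}
\dim\OO(Y)=|\JJ|\cdot\dim\OO(Y)^\JJ .
\end{equation}

The torsor $E$ splits over $F(E/B)$. By \cite[Lemma~1.8]{PSZ}, for every homogeneous
$a\in\Ch(G/P)$ there is a rational cycle $1\times a+\sum a'_i\times a_i$ with $\deg a_i<\deg a$.
By induction on the degree, the map $\OO(Z)\to\OO(Y)/A_P^+\OO(Y)$ is surjective. It factors through
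$\OO(\JJ)$. By Nakayama's lemma the $A_P$-module $\OO(Y)$ has $|\JJ|$ generators, so
$\dim\OO(Y)\le|\JJ|\cdot\dim A_P$. Together with \eqref{count} this gives $A_P=\OO(Y)^\JJ$.

In particular, $\OO(Z)$ is a free graded $A$-module with fiber $\OO(\JJ)$. The Poincar\'e polynomial
of $\OO(\JJ)$ is thus the quotient of those of $\Ch(G/B)$ and $A$. This quotient is the stated product
by \cite[Lemma~5.2 and Proposition~5.10]{PSZ}.
\end{proof}

\begin{thm}\label{reduction}
For every standard parabolic subgroup $P$ we have
$$
\JJ(E_{F(E/P)})=\JJ(E)\cap P,
$$
where the intersection is taken in the group scheme $G_{\ff_p}$.
\end{thm}

\begin{proof}
Set $K=F(E/P)$ and $\JJ=\JJ(E)$. Restriction to the generic fiber
$\Ch(E/B\times E/P)\to\Ch((E/B)_K)$ is surjective. Over a splitting field it takes $a\times1$ to $a$
and kills $a\times a'$ if $\deg a'>0$. In other words, it is restriction of functions from
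$Z\times Z_P$ to $Z\times\{o\}$.

Hence $\JJ(E_K)$ is the intersection of $Z\times\{o\}$ with the subscheme of $Z\times Z_P$ defined by
$A_P^+$. By Theorem~\ref{rational} that subscheme is the fiber of the quotient map for the free
action of $\JJ$. So it is the orbit $\{(g\cdot o,\,g\cdot o)\mid g\in\JJ\}$. The stabilizer of
$o\in G/P$ is $P$, and the formula follows.
\end{proof}

Steenrod operations preserve rational cycles. By Theorem~\ref{steenrod}, the resulting
restrictions on the $J$-invariant (cf.\ \cite[4.12 and 4.13]{PSZ}) take the same form for all groups.

\begin{cor}
Assume that $\operatorname{char}F\ne p$. Then the subscheme $\JJ(E)\cdot o$ of
$(G/B)_{\overline\ff_p}$ is stable under every $b\in B(\overline\ff_p)$ with $\Ad(b)e=e+e^{[p]}$.
\end{cor}


\section{Applications}

We begin with the generators of $\CH(G)$.

\begin{prop}\label{degrees}
The group of indecomposable elements of degree $d\ge1$ in $\CH(G)$ is the cokernel of the transpose of
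$$
\ad e\colon\fg_{-d}\to\fg_{-d+1}.
$$
In particular, the number of indices $i$ with $d_i=d$ in \eqref{kac} is the dimension of the kernel of
$\ad e$ on $\fg_{-d}\otimes\ff_p$.
\end{prop}

\begin{proof}
By Theorem~\ref{main} the ring $\CH(G)$ is the quotient of the polynomial ring $\OO(U^-)$ by
the coordinates of $\Ad(u)e-e$. The linear part of this map is $\xi\mapsto[\xi,e]$.
\end{proof}

Next we describe the centralizer $G^e$ of $e$ in the whole group.

\begin{prop}
Multiplication is an isomorphism of $\zz$-schemes $C\times B^e\to G^e$. The scheme-theoretic fiber of the
Springer map $G\times^B\fu\to\fg$ over $e$ is $\Spec\CH(G)$. Over $\overline\ff_p$ the Springer map is
purely inseparable of degree $p^{k_1+\cdots+k_r}$ over its image.
\end{prop}

\begin{proof}
The fiber consists of the points $gB$ with $\Ad(g^{-1})e\in\fu$. This is the subscheme $\tau=0$ of $Z$,
which is $C$. If $g$ is a point of $G^e$, then $gB$ lies in the fiber. So $g=u\beta$ for unique points
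$u$ of $C$ and $\beta$ of $B$, and $\beta$ centralizes $e$.

Over $\overline\ff_p$ the orbit of $e$ has dimension $\dim G-\dim T=\dim(G\times^B\fu)$ by \ref{regular}.
So it is open in the image. Over this orbit the map is flat by homogeneity. Its fibers are local schemes of
length $\dim\Ch(G)=p^{k_1+\cdots+k_r}$.
\end{proof}

We say that $E/P$ is \emph{generically split at $p$} if $E$ becomes trivial over a finite extension of
$F(E/P)$ of degree prime to $p$.

\begin{prop}\label{gensplit}
The variety $E/P$ is generically split at $p$ if and only if $\Lie\JJ(E)\cap\fp=0$.
\end{prop}

\begin{proof}
A torsor $E'$ splits over an extension of degree prime to $p$ if and only if all cycles modulo $p$ on
$E'/B$ are rational. Indeed, one implication follows by transfer and the other by considering
the class of a point. By Theorem~\ref{rational} this happens if and only if $\JJ(E')$ is trivial.
Now apply Theorem~\ref{reduction}. An infinitesimal group is trivial if and only if its Lie algebra is zero.
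\end{proof}

Finally, we express the motivic results of \cite{PSZ} and \cite{PS21} in our terms.
The group algebra $\Lambda=\OO(\JJ(E))^*$ is local, since $\JJ(E)$ is unipotent.

\begin{prop}
The Chow group of $\RR_p(E)$ over a splitting field is a free $\Lambda$-module of rank one.
The number of twists of $\RR_p(E)$ in the complete decomposition of $\M(E/P;\ff_p)$ is the number of free
summands of the $\Lambda$-module $\OO(Z_P)\otimes\ff_p$.
\end{prop}

\begin{proof}
We work over $\ff_p$. The class of the diagonal of $E/P$ is rational, hence $\JJ(E)$-invariant. So Poincar\'e duality on
$\OO(Z_P)$ is equivariant. By Theorem~\ref{rational}, the rational correspondences between $E/B$ and $E/P$,
in either direction, are exactly the $\Lambda$-linear maps between $\OO(Z)$ and $\OO(Z_P)$.

The action on $Z$ is free, so $\OO(Z)$ is a projective, hence free, graded $\Lambda$-module.
By Rost nilpotence \cite{CGM}, rational idempotents and rational isomorphisms between summands lift to $F$
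(see \cite[\S2]{PSZ}). Hence the indecomposable summands of $\M(E/B;\ff_p)$, which are the twists of
$\RR_p(E)$, correspond to free modules of rank one. For the same reason, a sum of such twists splits off
$\M(E/P;\ff_p)$ if and only if the corresponding free module splits off $\OO(Z_P)$.
\end{proof}


\section{Examples}

\paragraph{The group $\PGL_n$.}
Let $V=\zz[y]/(y^n)$ and let $e$ be multiplication by $y$. Then $U^-$ consists of the unipotent maps which
do not raise the degree in $y$. A point $u$ of $U^-$ centralizes $e$ modulo scalars if and only if
$ueu^{-1}=e+h$ for a scalar $h$. Since $u(1)=1$, this means that $u$ is the substitution
$y\mapsto y+h$ and that $(y+h)^n=y^n$. We obtain
$$
\CH(\PGL_n)=\zz[h]\big/\big(\tbinom ni h^i,\ 1\le i\le n\big),
$$
with $h$ primitive. Modulo $p$ the group $C$ is $\alpha_{p^k}$, where $p^k\parallel n$.
If the index of a central simple algebra has $p$-primary part $p^j$, then $\JJ=\alpha_{p^j}$ by
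\cite[\S7]{PSZ}. The element $b$ of Theorem~\ref{steenrod} may be taken to be the substitution $y\mapsto y+y^p$.

\paragraph{Type $\mathrm G_2$.}
Let $\alpha$ and $\beta$ be the short and the long simple root. Then
$$
\Ad(x_{-2\alpha-\beta}(c))\,e=e\pm2c\,f_{\alpha+\beta}\pm3c^2f_{3\alpha+2\beta}.
$$
So $C$ contains the subgroup $2c=c^2=0$ of the root group of height $-3$. By Kac's table
$C_{\ff_2}$ has order two, so it is the Frobenius kernel of this root group. It is the group $\JJ(E)$
of every octonion division algebra, and its regular representation corresponds to the Rost motive.

\paragraph{Type $\D_4$.}
Let $\alpha_2$ be the central simple root. For distinct $i,j\in\{1,3,4\}$ we have
$[e,f_{\alpha_2+\alpha_i+\alpha_j}]=\pm f_{\alpha_2+\alpha_i}\pm f_{\alpha_2+\alpha_j}$. Hence
$$
v_3=f_{\alpha_1+\alpha_2+\alpha_3}+f_{\alpha_1+\alpha_2+\alpha_4}+f_{\alpha_2+\alpha_3+\alpha_4}
$$
commutes with $e$ in characteristic $2$. It accounts for the generator of codimension $3$.

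\paragraph{Type $\E_8$.}
The numbers $d_i$ are distinct for each $p$. By Proposition~\ref{degrees} the algebra $\Lie C_{\ff_p}$ has a basis
of vectors $v_{d_i}\in\fg_{-d_i}\otimes\ff_p$. The graded subalgebra $\Lie\JJ(E)$ is spanned by those $v_{d_i}$ for
which $j_i\ne0$.

Call the smallest subdiagram whose Levi subalgebra contains $v_d$ the \emph{support} of $v_d$.
The negative root vectors of a standard Levi subalgebra commute with the $e_\alpha$ for all simple roots $\alpha$
outside it. So the support is found by applying Proposition~\ref{degrees} and
\cite[Table~4.13]{PSZ} to the derived groups of the Levi subgroups:

\medskip
\begin{center}
\begin{tabular}{l||c|c|c|c||c|c||c}
$p$ & \multicolumn{4}{c||}{$2$} & \multicolumn{2}{c||}{$3$} & $5$\\ \hline
$d$ & $3$ & $5$ & $9$ & $15$ & $4$ & $10$ & $6$\\ \hline
support of $v_d$ & $\D_4$ & $\D_6$ & $\E_7$ & $\E_8$ & $\E_6$ & $\E_8$ & $\E_8$
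\end{tabular}
\end{center}
\medskip

Let $P_m$ be the maximal parabolic subgroup obtained by removing the vertex $m$. By
Proposition~\ref{gensplit} the variety $E/P_m$ is generically split at $p$ if and only if $m$ belongs to the support
of $v_{d_i}$ whenever $j_i\ne0$. The vertices $m=2,3,4,5$ of the subdiagram $\D_4$ always satisfy this condition,
in agreement with \cite[Example~3.6]{PSZ}.


\end{document}
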